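\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage{natbib}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{oproblem}{Open problem}[section]
\numberwithin{equation}{section}

\newcommand{\calX}{\mathcal{X}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Es}{\mathcal{E}^{\star}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathsf{mix}}}
\newcommand{\gps}{\gamma_{\mathsf{ps}}}
\newcommand{\pimin}{\pi_\star}
\newcommand{\nnz}{\mathsf{nnz}}
\newcommand{\Id}{\mathrm{Id}}
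\newcommand{\one}{\mathbf{1}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\trn}{^\intercal}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\tv}[1]{\lVert #1\rVert_{\mathsf{TV}}}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}

\title{Computing the Mixing Time of Non-reversible\\ Markov Chains in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the total variation mixing time of any ergodic Markov chain on $n$ states can be approximated from its transition matrix $P$ in time
$$\bigO\bigl(\nnz(P)\,(n\,\tmix)^{\alpha}\bigr)$$
for every fixed $\alpha>0$, where $\nnz(P)$ is the number of non-zero entries. The approximation factor is $2+\eps$, and it is $1+\eps$ if the total variation threshold may move by $\eps$. At this cost, earlier methods reach the pseudo-spectral gap, which determines $\tmix$ only up to a factor $\log(1/\pimin)$, with $\pimin$ the smallest stationary probability. We also compute the law of the chain after $k$ steps, to total variation error $\eps$, in time $\bigO(\nnz(P)(nk)^\alpha)$ for fixed $\eps$. Neither result requires reversibility, laziness or a bound on $\pimin$. The main tool is a way of sparsifying skipped chains which preserves the evolution of a given distribution in total variation.
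\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}
Consider an ergodic Markov chain on a set $\calX$ of $n$ states, with transition matrix $P$ and stationary distribution $\pi$. The number of steps it needs to forget its initial state is the mixing time $\tmix$, defined in \eqref{eq:tmix}. One usually works with a spectral surrogate. Without reversibility, the standard choice is the pseudo-spectral gap $\gps$ of \citet{paulin}, which satisfies
\begin{equation}
\label{eq:paulin}
\frac{1}{2\gps}\le\tmix\le\frac1{\gps}\log\frac{4e}{\pimin},\qquad \pimin=\min_{x}\pi(x).
\end{equation}
\citet{wk} found how long a trajectory must be for $\gps$ to be estimated within a constant factor, and they took care to keep matrix multiplication out of their estimator. The surrogate has a price, however. The logarithm in \eqref{eq:paulin} cannot be removed, and it may be of order $n$. Even when $P$ is known exactly, obtaining $\tmix$ itself has required either dense matrix computations or following the chain for $\tmix$ steps (Table~\ref{tab}). We show that neither is necessary. When $\tmix$ is polynomial in $n$, it can be approximated in little more than the time it takes to read $P$.

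\subsection{Motivation and applications}
The mixing time governs the burn-in of a Markov chain Monte Carlo method and the generalization bounds available for Markovian data. When it is inferred from a trajectory \citep{hsu,wk,wolfer}, the data are summarized by empirical transition matrices. These are sparse, since a trajectory of length $m$ contains at most $m$ distinct transitions, and they are typically not reversible. Any plug-in estimator therefore has to compute a mixing parameter of a sparse non-reversible matrix. The same task arises when a sampler is studied on an explicit state space. There, \citet{marathon} use repeated squaring and report that the mixing time is by far their most expensive computation.

Behind this lies a more basic question: given a distribution $\mu$ and an integer $k$, what is $\mu P^k$? This is the transient analysis of a Markov model. The direct method costs $k$ matrix--vector products, which is prohibitive when the chain has widely separated time scales.

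\subsection{Main contributions}
Our algorithms are randomized. Below, $\alpha>0$ is an arbitrary constant, $c$ is a universal constant, and the failure probability is fixed.
\begin{enumerate}
\item[$\star$] Theorem~\ref{thm:law}. For every stochastic matrix $P$, every distribution $\mu$ and every $k$, we compute $\mu P^k$ to total variation error $\eps$ in time
$$\bigO\bigl(\nnz(P)\,(nk)^\alpha\,\eps^{-c}\bigr).$$
\item[$\star$] Theorem~\ref{thm:mix}. For every ergodic $P$ and $0<\eps<\xi<1/2$, we compute an integer $\widehat t$ with
$$\tmix(\xi)\le\widehat t\le(1+\eps)\,\tmix(\xi-\eps)$$
in time $\bigO(\nnz(P)(n\,\tmix(\xi-\eps))^\alpha\eps^{-c})$. The mixing time is taken from the worst initial state, however small its stationary probability.
\item[$\star$] Corollary~\ref{cor:mix}. In particular, we approximate $\tmix$ within a factor $2+\eps$.
\item[$\star$] Proposition~\ref{prop:sketch}. We compute a low-dimensional sketch which bounds, for any given signed measure, how long it persists under the chain. This tells a sparsifier which transitions it must keep.
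\end{enumerate}

\subsection{Outline}
The rest of Section~\ref{sec:intro} reviews earlier work and fixes notation. Our plan is to replace the skipped chain $P^B$ by a sparse chain, and to repeat this a bounded number of times. No sparse matrix can approximate all rows of $P^B$ in total variation, so the replacement must be adapted to $\mu$.

Section~\ref{sec:sparse} builds the sampler. The damage caused by resampling a transition is a product of two factors: how unevenly the mass arrives there, and how long the resulting error persists. We estimate the second factor and protect the transitions where it is large. This appears circular, because persistence involves the very powers of $P$ that we wish to compute. We break the circle with a perturbation expansion of bounded order.

Section~\ref{sec:main} bounds the first factor by an entropy argument and proves the main theorems. The resulting estimate is nearly unbiased at every state, and this lets us certify the worst initial state without locating it. Section~\ref{sec:alg} gives pseudo-code and counts operations. Section~\ref{sec:proofs} contains the deferred proofs.

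\subsection{Related work}

\subsubsection{Reversible setting}
For a reversible chain in continuous time, \citet{osv} apply the heat kernel to a vector in nearly linear time and to high precision. They approximate the exponential by a rational function on the real line. The mixing time can then be read from a few random columns of the kernel, by the identity \eqref{eq:columns} below. This approach relies on a real spectrum. The eigenvalues of a non-reversible chain can cluster along the entire unit circle, and there $z^k$ has no good rational approximation of low degree.

\subsubsection{General, non-reversible setting}
Solvers for directed Laplacians \citep{cohen17,cohen18,ajss} compute stationary distributions, hitting times and PageRank vectors in nearly linear time. These quantities are sums over time, and they do not reveal the law at a prescribed step.

The closest work is that of \citet{sv}, who introduce singular value approximation and construct such an approximation of $P^k$ in nearly linear time. It preserves the stationary probabilities of cuts, and it yields $\gps$ within a constant factor. Its guarantee is in $\ell_2(\pi)$. For a point mass, an $\ell_2(\pi)$ operator error $\eps$ gives a total variation bound of $\eps/\sqrt{\pimin}$, and compensating for this loss takes about $n/\pimin\ge n^2$ entries. To our knowledge, no subquadratic algorithm was known for either of our two problems on sparse chains with $k$ or $\tmix$ of order $n$.

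{\renewcommand{\arraystretch}{1.4}
\begin{table}[t]
\centering\small
\begin{tabular}{l|c|c|c}
Method & Time for $\mu P^k$ & Time for $\tmix$ & Factor for $\tmix$\\\hline
Repeated squaring & $\tO(n^{\omega_{\mathsf{mm}}})$ & $\tO(n^{\omega_{\mathsf{mm}}})$ & exact\\\hline
Step-by-step evolution & $\bigO(\nnz\cdot k)$ & $\tO(\nnz\cdot\tmix)$ & $\bigO(1)$\\\hline
Via \citet{sv} & $\tO(\nnz+n/\pimin)$ & $\tO(\nnz)$ & $\bigO(\log(1/\pimin))$\\\hline
Theorem~\ref{thm:law}, Corollary~\ref{cor:mix} & $\bigO(\nnz\,(nk)^\alpha)$ & $\bigO(\nnz\,(n\tmix)^\alpha)$ & $2+\eps$
\end{tabular}
\caption{Running times for a general chain at constant accuracy. Here $\omega_{\mathsf{mm}}\ge2$ is the matrix multiplication exponent, and tildes hide logarithms of $n$, $k$, $\tmix$ and $1/\pimin$. The second row uses random columns for $\tmix$. The third row lists direct consequences of the cited sparsifier.}
\label{tab}
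\end{table}}

\subsubsection{Other access models}
The mixing tester of \citet{batu} and the bidirectional estimator of \citet{banerjee} simulate the chain, so their cost grows at least linearly with the number of steps. \citet{wolfer} estimates $\tmix$ from a trajectory through contraction coefficients of skipped chains. For chains on exponentially large spaces that are described by circuits, \citet{bbm} prove hardness results. In this paper the matrix is listed explicitly.

\subsubsection{Origin of the tools}
The notion of approximation in Definition~\ref{def:sv} is due to \citet{sv}. Sparsification by alternating weights along short cycles is due to \citet{chu}; see also \citet{stz}. The use of bundles of spanners to control effective resistances is due to \citet{koutis}. Correcting crude matrix powers by a truncated perturbation series is an idea from small-space algorithms \citep{akmpsv}. Entropy dissipation is a classical tool. Our additions are the error analysis in total variation, the recursive sketch of persistence, and the certificate for the worst initial state.

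\subsection{Preliminaries}

\subsubsection{Notation}
Measures are row vectors and functions are column vectors. We write $e_x$ for the point mass at $x$, $\one$ for the constant function, $\circ$ for the entry-wise product, and $|\cdot|$ for the Euclidean norm. Inequalities between arrays, and quotients and square roots of vectors, are entry-wise. We count operations in exact real arithmetic at unit cost.

\subsubsection{Ergodic Markov chains and mixing time}
For $\xi\in(0,1/2)$, let
\begin{equation}
\label{eq:tmix}
d(t)=\max_{x}\tv{e_xP^t-\pi},\qquad \tmix(\xi)=\min\{t\ge1: d(t)<\xi\},\qquad\tmix=\tmix(1/4).
\end{equation}
If any two rows of a stochastic matrix are within $\beta$ in total variation, then the matrix contracts that distance by the factor $\beta$. Consequently $d$ is non-increasing and $d(2t)\le2d(t)^2$ \citep[Chapter~4]{lp}.

\subsubsection{Parameters}
Fix $\alpha\in(0,1/2)$. Let $N>n$ be an integer that exceeds a sufficiently large constant depending on $\alpha$. Let $\zeta\in[N^{-10},1]$ be an accuracy parameter, and put
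$$B=\lceil N^\alpha\rceil,\qquad r=\lceil60/\alpha\rceil,\qquad\kappa=\zeta/B.$$
A \emph{horizon} is an integer $H=B^L\le N^2$, so that $L\le2/\alpha$. From now on $\bigO$ hides constants depending on $\alpha$, and $\tO$ also hides powers of $\log N$ with exponents depending on $\alpha$. Any quantity that is $\tO(1)$ is thus at most $B$.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability below every fixed negative power of $N$, uniformly in the inputs. We intersect polynomially many such events without comment. A matrix is \emph{sparse} if it has at most $n(B/\zeta)^c$ non-zero entries. A procedure is \emph{fast} if w.o.p.\ its running time is at most $(B/\zeta)^c$ times the number of non-zero entries of its input. In both cases $c$ is universal. All claims that a procedure is fast are verified in Section~\ref{sec:complexity}.

\subsubsection{The Hilbert space \texorpdfstring{$\ell_2(\nu)$}{l2(nu)}}
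Let $\nu>0$ be a measure. For a row $u$ and a column $h$, set
$$\nrm u^2=\sum_x u(x)^2/\nu(x),\qquad\nrm h^2=\sum_x\nu(x)h(x)^2,\qquad\chi_x=e_x\trn/\nu(x).$$
A matrix $M\ge0$ is \emph{admissible} if $\nu M\le\nu$ and all its rows have the same sum, which lies in $(0,1)$. By the Cauchy--Schwarz inequality, $M$ is then a strict contraction for both norms. The \emph{energies}
$$\En_M(u)=\nrm u^2-\nrm{uM}^2,\qquad\Es_M(h)=\nrm h^2-\nrm{Mh}^2$$
are therefore positive definite. For matrices, $\En_M(\Psi)$ is the sum over the rows of $\Psi$, and $\Es_M(\Phi)$ is the sum over the columns of $\Phi$.

Given a horizon $H$, we use power series in $z$ modulo $z^H$, and we write $G_M=\sum_{t<H}z^tM^t$. A \emph{trajectory} is a series $\phi=\sum_{t<H}z^t\phi_t$ of rows, with norm $\tn\phi^2=\sum_{t<H}\nrm{\phi_t}^2$. Thus $\tn{uG_M}$ measures how long $u$ persists under $M$. For a scalar series $f$, the triangle inequality gives
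\begin{equation}
\label{eq:young}
\tn{f\phi}\le\Bigl(\sum_t|f_t|\Bigr)\tn\phi .
\end{equation}

\subsubsection{Results used as black boxes}
In the following statements all dimensions are polynomial in $N$.
\begin{enumerate}[(F1)]
\item \citep[Theorem~2]{ajss} If $A\ge0$ has row sums at most $1-N^{-\bigO(1)}$, then linear systems in $\Id-A$ or its transpose can be solved to any inverse polynomial relative residual in time $\nnz(\Id-A)N^{o(1)}$.
\item \citep[Theorem~1.2]{lsy} For a fixed integer $j\ge1$, a graph with $v$ vertices and $m$ edges can be split in time $\bigO(mv^{1/(j+1)})$ into edge-disjoint cycles of length $\bigO(\log v)^j$ and $\bigO(v)$ other edges.
\item \citep{bs} Given such a graph with positive edge lengths, one finds in expected time $\bigO(m\log v)$ a \emph{spanner}: a subgraph with $\bigO(v\log v)$ edges in expectation which preserves all distances within a factor $\bigO(\log v)$.
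\item \citep[Theorem~4.1.1]{tropp} Let $Z_i$ be fixed matrices with $\sum_i Z_iZ_i\trn\preceq\beta^2\Id$ and $\sum_i Z_i\trn Z_i\preceq\beta^2\Id$. For independent uniform signs $\sigma_i$, the operator norm of $\sum_i\sigma_iZ_i$ is at most $\beta\log N$ w.o.p.
\item \citep{achlioptas} Let $\Xi$ have $j=\lceil\log^2N\rceil$ columns and independent uniform entries $\pm j^{-1/2}$. For each fixed row $v$, we have $|v|/2\le|v\Xi|\le2|v|$ w.o.p.
\end{enumerate}
The algorithms in (F1)--(F3) are randomized. Their failure can be detected, so we repeat them until they succeed.

Let $\mu\ge0$ be non-zero and let $\eta\ge N^{-20}$. Applying (F1) with right-hand side $\mu+2\eta\nrm\mu_1\one\trn$ gives a measure $\nu$ such that
\begin{equation}
\label{eq:pad}
\mu+\eta\nrm\mu_1\one\trn\le\nu(\Id-A)\le\mu+3\eta\nrm\mu_1\one\trn .
\end{equation}
Since $(\Id-A)^{-1}\ge\Id$, this $\nu$ is at least $\nu(\Id-A)$, and in particular it is positive. We can also obtain \eqref{eq:pad} with $A^B$ in place of $A$, at $B$ times the cost. To do so, solve the system for the chain on $\calX\times\mathbb Z_B$ whose second coordinate counts steps, and keep layer $0$.

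\section{Sparse substitutes for a skipped chain}
\label{sec:sparse}
Throughout this section, $A\ge0$ has constant row sums and $\Gamma=A^B$ is admissible for a given measure $\nu$. The matrix $\Gamma$ may be dense, and it is never formed. We call a matrix \emph{explicit} when its non-zero entries are listed.

\subsection{Properties of singular value approximation}

\begin{definition}
\label{def:sv}
Let $\calK$ be the set of matrices $M\ge0$ such that $M\one=\Gamma\one$, $\nu M=\nu\Gamma$, and
$$|u(M-\Gamma)h|\le\kappa\sqrt{\En_\Gamma(u)\Es_\Gamma(h)}\qquad\text{for all }u,h.$$
\end{definition}
The set $\calK$ is convex, it contains $\Gamma$, and its elements are admissible.

\begin{lemma}
\label{lem:step}
Let $M$ be admissible, and let $v$ be a row with $|vh|\le a\sqrt{\Es_M(h)}$ for all $h$. Then for every row $u$,
$$\bigl|\nrm{uM+v}^2-\nrm{uM}^2\bigr|\le2a\sqrt{\En_M(u)}+a^2 .$$
Consequently, if $|u(M'-M)h|\le\beta\sqrt{\En_M(u)\Es_M(h)}$ for all $u,h$, with $\beta\le1$, then $|\En_{M'}-\En_M|\le3\beta\En_M$ and $|\Es_{M'}-\Es_M|\le3\beta\Es_M$.
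\end{lemma}
\begin{proof}
Since $\Es_M(h)\le\nrm h^2$, duality gives $\nrm v\le a$. The cross term in $\nrm{uM+v}^2$ is $2vh$ with $h=(uM/\nu)\trn$. In orthonormal coordinates $M$ becomes a matrix $W$ with $0\preceq T=WW\trn\preceq\Id$, and
$$\Es_M(h)=u(T-T^2)u\trn\le u(\Id-T)u\trn=\En_M(u).$$
This proves the first claim. For the second, take $v=u(M'-M)$, and then exchange the roles of rows and columns.
\end{proof}

In particular, the energies of any element of $\calK$ are within a factor $3/2$ of those of $\Gamma$.

We next expand $G_M$ around a \emph{center} $M_0\in\calK$. For matrices $D_1,\dots,D_j$, define the symmetric multilinear expression
$$F[D_1,\dots,D_j]=\sum G_{M_0}\,zD_{i_1}\,G_{M_0}\cdots zD_{i_j}\,G_{M_0},$$
where the sum is over all orderings of $1,\dots,j$. For $j=0$ it equals $G_{M_0}$. Given a list $M_1,M_2,\ldots\in\calK$, with repetitions allowed, put $D_i=M_i-M_0$ and $F_I=F[(D_i)_{i\in I}]$. Expanding powers, and then sorting terms by the position of $\Delta$, gives
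\begin{equation}
\label{eq:series}
G_{M_0+D}=\sum_{j\ge0}\frac1{j!}F[\underbrace{D,\dots,D}_{j}],\qquad
F[(D_i)_{i\in I},\Delta]=\sum_{J\subseteq I}F_J\,z\Delta\,F_{I\setminus J}.
\end{equation}

\begin{lemma}
\label{lem:energy}
For every row $u$, the following hold.
\begin{enumerate}[$(i)$]
\item For all $t<H$, we have $\nrm{(uF_I)_t}\le|I|!\,(8\kappa)^{|I|}\nrm u$.
\item If $|I|\le r$, then $\sum_{t<H}(t+1)\En_\Gamma((uF_I)_t)\le6\max_{J\subseteq I}\tn{uF_J}^2$.
\end{enumerate}
\end{lemma}
The proof is in Section~\ref{sec:proof-energy}. It follows that on $\calK$ the map $M\mapsto G_M$ is essentially a polynomial of bounded degree. Call a trajectory \emph{negligible} for $u$ if each of its coefficients has norm at most $N^{-50}\nrm u$.

\begin{lemma}
\label{lem:poly}
The following identities hold up to trajectories that are negligible for $u$.
\begin{enumerate}[$(i)$]
\item For $M\in\calK$ and $D=M-M_0$, the trajectory $uG_M$ equals $\sum_{j\le r}uF[D,\dots,D]/j!$, with $j$ arguments in the $j$th term.
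\item For $|I|\le r$, the trajectory $uF_I$ equals $\sum_\theta c_\theta\,uG_{M(\theta)}$. Here $\theta$ ranges over the grid $\{0,1/r^2,\dots,r/r^2\}^I$, the coefficients $c_\theta=\bigO(1)$ depend only on $r$ and $|I|$, and $M(\theta)=M_0+\sum_{i\in I}\theta_iD_i$ is a convex combination of $M_0$ and the $M_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:series} and Lemma~\ref{lem:energy}$(i)$, the coefficients of the remainder in $(i)$ have norm at most $2(8\kappa)^{r+1}\nrm u=\bigO(N^{-60})\nrm u$. For $M=M(\theta)$, the sum in $(i)$ is a polynomial in $\theta$ of degree at most $r$ in each variable. Its coefficient of $\prod_{i\in I}\theta_i$ is $uF_I$. Lagrange interpolation on the grid proves $(ii)$.
\end{proof}

\subsection{Sampling a skipped chain}
The next lemma constructs an unbiased sparse substitute for $\Gamma$. Its error is small for a given past $\phi$ and a given future $F$, provided that a matrix $\Phi$ describing the future is supplied. The past is not needed as input.

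\begin{lemma}[Sampling]
\label{lem:sample}
There is a set $\mathcal Q$ of polynomially many rows, depending only on $A$, and a fast procedure \textsc{Sample}$(A,\nu,\Phi)$ with the following properties. Given any matrix $\Phi$ with $n$ rows and $\tO(1)$ columns, it returns an explicit sparse matrix $S\ge0$ such that:
\begin{enumerate}[$(i)$]
\item $S\one=\Gamma\one$ and $\nu S=\nu\Gamma$ always, and $\E S=\Gamma$.
\item $S\in\calK$ w.o.p.
\item Let a trajectory $\phi$, a matrix series $F$ and a matrix $\Psi$ be fixed in advance. Suppose that
\begin{align}
\sum_{t<H}|\phi_t(\chi_a-\chi_{a'})|&\le|\Psi(\chi_a-\chi_{a'})|&&\text{for all }a,a'\in\calX,\label{eq:past}\\
\tn{qF}&\le|q\Phi|&&\text{for all }q\in\mathcal Q.\label{eq:future}
\end{align}
Then w.o.p.
$$\tn{\phi(S-\Gamma)F}^2\le\kappa^2\,\En_\Gamma(\Psi)\,\frac{\Es_\Gamma(\Phi)}{n}.$$
\end{enumerate}
\end{lemma}
The proof is in Section~\ref{sec:proof-sample}.

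\subsection{Sketching persistence}
To apply Lemma~\ref{lem:sample}, we need a matrix $\Phi$ that satisfies \eqref{eq:future} and has energy $\tO(n)$.

\begin{definition}
A \emph{sketch} of a finite family of matrix series, relative to an admissible matrix $M$, is a random matrix $\Phi$ with $\tO(1)$ columns and the following two properties. First, $\Es_M(\Phi)=\tO(n)$ w.o.p. Second, for each fixed row $u$, w.o.p.\ we have $\tn{uF}\le|u\Phi|$ for every $F$ in the family.
\end{definition}

Sketches relative to different elements of $\calK$ are the same thing, because their energies are comparable. We write $[\Phi,\Phi']$ for the juxtaposition of two matrices.

\begin{proposition}
\label{prop:sketch}
For every horizon $H=B^L$, there are fast procedures for the following tasks.
\begin{enumerate}
\item[$(a_L)$] Given $\nu$ and an explicit admissible matrix $A$, compute a sketch of $G_A$ relative to $A$.
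\item[$(b_L)$] Given $\nu$, a matrix $A$ with $\Gamma=A^B$ admissible, an explicit $S\in\calK$ and $\theta\in[0,1]$, compute a sketch of $G_M$ relative to $\Gamma$, where $M=\theta\Gamma+(1-\theta)S$. No matrix $S$ is needed when $\theta=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
We prove $(a_0)$, then $(a_L)\Rightarrow(b_L)$, and then $(b_L)\Rightarrow(a_{L+1})$.

\medskip
\emph{The base case.} For $H=1$ we have $\tn{uG_A}=\nrm u$. Take $\Phi=2\operatorname{diag}(\nu)^{-1/2}\Xi$, with $\Xi$ as in (F5). Its energy is at most the sum of the squared norms of its columns, which is $4n$.

\medskip
\emph{From $(a_L)$ to $(b_L)$.} Take the center $M_0=\textsc{Sample}(A,\nu,0)$, which lies in $\calK$ w.o.p. We claim the following for each $k\le r$.
\begin{quote}
Consider a list of at most $r$ elements of $\calK$, of which $k$ are copies of $M$ and the others are explicit. Then we can compute a sketch, relative to $\Gamma$, of the family $(F_I)$, where $I$ runs over all subsets of the list.
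\end{quote}
The claim implies $(b_L)$. Indeed, apply it to $r$ copies of $M$. A negligible trajectory has norm at most $\nrm u\le\tn{uF_\emptyset}$, so Lemma~\ref{lem:poly}$(i)$ gives $\tn{uG_M}\le(e+1)\max_I\tn{uF_I}$. We return four times the sketch.

We prove the claim by induction on $k$. For $k=0$, all the matrices $M(\theta)$ of Lemma~\ref{lem:poly}$(ii)$ are explicit elements of $\calK$, and they include $M_0$. Sketch each $G_{M(\theta)}$ by $(a_L)$, juxtapose these $\bigO(1)$ sketches, and multiply the result by a sufficiently large constant.

For $k\ge1$, remove one copy of $M$ from the list and proceed as follows.
\begin{enumerate}
\item Compute a sketch $\Phi'$ for the shortened list, by induction.
\item Draw $\widehat S=\textsc{Sample}(A,\nu,\Phi')$ and put $\widehat M=\theta\widehat S+(1-\theta)S$. This is an explicit matrix, and it lies in $\calK$ w.o.p.
\item Compute a sketch $\Phi''$ for the shortened list with $\widehat M$ appended, again by induction.
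\end{enumerate}
We show that $2[\Phi',\Phi'']$ is a sketch for the original list. Its width and energy are as required. The subsets of the shortened list are handled by $\Phi'$. For the other subsets, fix $u$ and let $I$ be a subset of the shortened list. By multilinearity and \eqref{eq:series},
\begin{equation}
\label{eq:swap}
uF[(D_i)_{i\in I},M-M_0]=uF[(D_i)_{i\in I},\widehat M-M_0]-\theta z\sum_{J\subseteq I}uF_J\,(\widehat S-\Gamma)\,F_{I\setminus J}.
\end{equation}
The first term on the right has norm at most $|u\Phi''|$ w.o.p.

For a term of the sum, let $\phi=uF_J$. Both $\phi$ and $F_{I\setminus J}$ are determined before $\widehat S$ is drawn. Since $\mathcal Q$ depends only on $A$, the sketch $\Phi'$ satisfies \eqref{eq:future} for $F_{I\setminus J}$ w.o.p. Let $\Psi$ have the rows $\sqrt{(1+\log H)(t+1)}\,\phi_t$ for $t<H$. Then \eqref{eq:past} follows from the Cauchy--Schwarz inequality and $\sum_{t<H}(t+1)^{-1}\le1+\log H$. By Lemma~\ref{lem:energy}$(ii)$, w.o.p.
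$$\En_\Gamma(\Psi)\le6(1+\log H)\max_{J'\subseteq J}\tn{uF_{J'}}^2=\tO(1)\,|u\Phi'|^2 .$$
Lemma~\ref{lem:sample}$(iii)$ now bounds the norm of the term by $\tO(\kappa)|u\Phi'|$. There are at most $2^r$ terms and $\kappa\le1/B$, so the whole sum has norm at most $|u\Phi'|$. Hence \eqref{eq:swap} has norm at most $|u\Phi'|+|u\Phi''|$, which proves the claim.

\medskip
\emph{From $(b_L)$ to $(a_{L+1})$.} If $A$ is admissible, then so is $\Gamma=A^B$. Let $\Phi$ be a sketch of $G_\Gamma$ at horizon $H=B^L$, and put $\Phi^+=[\Phi,A\Phi,\dots,A^{B-1}\Phi]$. For fixed $u$, apply the sketch to the $B$ rows $uA^i$. W.o.p.,
$$\sum_{t<BH}\nrm{uA^t}^2=\sum_{i<B}\sum_{t<H}\nrm{uA^i\Gamma^t}^2\le\sum_{i<B}|uA^i\Phi|^2=|u\Phi^+|^2 .$$
The energy telescopes, so that
$$\Es_A(\Phi^+)=\sum_{i<B}\Es_A(A^i\Phi)=\Es_\Gamma(\Phi)=\tO(n).$$
We return $2\Phi^+\Xi$, with a fresh matrix $\Xi$ from (F5), which has $\tO(1)$ columns. W.o.p.\ we have $|2u\Phi^+\Xi|\ge|u\Phi^+|$. To bound the energy, write $\Es_A(h)=|Vh|^2$ for a square matrix $V$, and apply (F5) to each row of $V\Phi^+$.
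\end{proof}

\begin{remark}
In \eqref{eq:swap}, the factors on both sides of $\widehat S-\Gamma$ contain fewer copies of the dense matrix than the left-hand side does. This is what removes the circularity. We never need a sparsifier to preserve $\tn{uG_\Gamma}$ up to a relative error.
\end{remark}

\section{Computing the law of the chain and its mixing time}
\label{sec:main}

\subsection{Coarsening time}
We now choose $\nu$ to be the occupation measure of the initial distribution. With this choice, condition \eqref{eq:past} can be met at logarithmic cost.

\begin{lemma}
\label{lem:entropy}
Let $M\ge0$ have row sums $e^{-1/H}$, let $\mu\ge0$, and suppose that $\nu=\mu(\Id-M)^{-1}>0$. Then $\nrm\nu_1\le2H\nrm\mu_1$. Moreover, the trajectory $\phi=\mu G_M$ satisfies \eqref{eq:past} for a matrix $\Psi$ with $\En_M(\Psi)=\tO(\nrm\mu_1)$.
\end{lemma}
The proof is in Section~\ref{sec:proof-entropy}.

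\begin{proposition}
\label{prop:coarsen}
Let $H$ be a horizon, let $A\ge0$ have row sums $e^{-1/(BH)}$, and put $\Gamma=A^B$. Let $\mu\ge0$ be non-zero, and suppose that $\nu=\mu(\Id-\Gamma)^{-1}$ satisfies $\min_y\nu(y)\ge N^{-21}\nrm\mu_1$. There is a fast procedure \textsc{Coarsen}$(A,\nu,H)$ which returns an explicit sparse matrix $\widehat\Gamma\ge0$ with $\widehat\Gamma\one=\Gamma\one$ and $\nu\widehat\Gamma=\nu\Gamma$, such that
\begin{align}
\sum_{t<H}\E\nrm{\mu\widehat\Gamma^t-\mu\Gamma^t}_1&=\bigO(\zeta H\nrm\mu_1),\label{eq:c-err}\\
\sum_{t<H}\bigl|\E(\mu\widehat\Gamma^t)(y)-(\mu\Gamma^t)(y)\bigr|&=\bigO(\zeta\nu(y))\qquad\text{for every }y.\label{eq:c-bias}
\end{align}
\end{proposition}
\begin{proof}
Let $s=\lceil1/\zeta\rceil$ and $\Gamma_0=\Gamma$. For $i=1,\dots,s$, compute a sketch $\Phi_i$ of $G_{\Gamma_{i-1}}$, draw $S_i=\textsc{Sample}(A,\nu,\Phi_i)$, and set
$$\Gamma_i=\Gamma_{i-1}+\frac{S_i-\Gamma}s=\Bigl(1-\frac is\Bigr)\Gamma+\frac1s\sum_{j\le i}S_j .$$
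W.o.p.\ every $S_j$ lies in $\calK$, so Proposition~\ref{prop:sketch}$(b_L)$ provides the sketches. We return $\widehat\Gamma=\Gamma_s$.

\medskip
\emph{A uniform bound.} For a trajectory $\phi$, let $\calN_y(\phi)=\sum_{t<H}|\phi_t(y)|$. Suppose that $M\ge0$ satisfies $M\one=\Gamma\one$ and $\nu M=\nu\Gamma$. Then $\nu=\mu(\Id-M)^{-1}$, and therefore
\begin{equation}
\label{eq:uniform}
\calN_y(\mu G_M)\le\nu(y).
\end{equation}
Since $\mu\le\nu$, we have $\nrm\mu^2\le\nrm\mu_1$. A trajectory that is negligible for $\mu$ thus has
$$\calN_y\le HN^{-50}\sqrt{\nu(y)\nrm\mu_1}\le\nu(y)/s^2 .$$

\emph{One step.} Write
$$\mu G_{\Gamma_i}-\mu G_{\Gamma_{i-1}}=\frac1sT_i+E_i,\qquad T_i=\mu G_{\Gamma_{i-1}}\,z(S_i-\Gamma)\,G_{\Gamma_{i-1}}.$$
Suppose that $S_1,\dots,S_i\in\calK$. Apply Lemma~\ref{lem:poly}$(i)$ with center $\Gamma_{i-1}$ and
$$D=\Gamma_i-\Gamma_{i-1}=\frac1s\bigl((S_i-\Gamma_{i-1})-(\Gamma-\Gamma_{i-1})\bigr).$$
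The term of order one is $T_i/s$. By multilinearity, the term of order $j\ge2$ is $s^{-j}/j!$ times a signed sum of $2^j$ trajectories of the form $\mu F_I$. Each of them has $\calN_y=\bigO(\nu(y))$, by Lemma~\ref{lem:poly}$(ii)$ and \eqref{eq:uniform}. So $\calN_y(E_i)=\bigO(\nu(y)/s^2)$ w.o.p.

On every outcome, \eqref{eq:uniform} and admissibility show that $\calN_y(T_i)$ and $\calN_y(E_i)$ are $\bigO(H\nu(y))$. The exceptional event is therefore harmless, and
\begin{equation}
\label{eq:second}
\sum_{i\le s}\E\,\calN_y(E_i)=\bigO(\zeta\nu(y)).
\end{equation}

\emph{Conclusion.} Given the past, $S_i$ has mean $\Gamma$, so $\E T_i=0$. Together with \eqref{eq:second}, this proves \eqref{eq:c-bias}.

By Lemma~\ref{lem:entropy} applied to $\Gamma_{i-1}$, and by Lemma~\ref{lem:sample}$(iii)$, we have $\tn{T_i}=\tO(\kappa)\sqrt{\nrm\mu_1}$ w.o.p. The Cauchy--Schwarz inequality then gives
$$\sum_y\calN_y(T_i)\le\sqrt{H\nrm\nu_1}\;\tn{T_i}=\tO(\kappa)H\nrm\mu_1\le\zeta H\nrm\mu_1 .$$
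The exceptional event is harmless as before. Averaging over $i$, and adding \eqref{eq:second} summed over $y$, proves \eqref{eq:c-err}.
\end{proof}

Iterating the proposition gives the law at most times below the horizon.

\begin{proposition}
\label{prop:evolve}
Let $H$ be a horizon, let $A\ge0$ have row sums $e^{-1/H}$, and let $\mu\ge0$ be non-zero. Put $\bar\mu=\mu(\Id-A)^{-1}$. For $0\le K<H$, a fast procedure \textsc{Evolve}$(A,\mu,K,H)$ returns a non-zero measure $\widehat\mu_K\ge0$ such that
\begin{align}
\sum_{K<H}\E\nrm{\widehat\mu_K-\mu A^K}_1&=\bigO(\zeta H\nrm\mu_1),\label{eq:e-err}\\
\sum_{K<H}\bigl|\E\widehat\mu_K(y)-(\mu A^K)(y)\bigr|&=\bigO\bigl(\zeta\bar\mu(y)+HN^{-19}\nrm\mu_1\bigr)\qquad\text{for every }y.\label{eq:e-bias}
\end{align}
\end{proposition}
\begin{proof}
We use induction on $L$, where $H=B^L$. As $L=\bigO(1)$, the implied constants may grow at each step. For $H=1$, return $\mu$.

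Otherwise let $H'=H/B$ and $\Gamma=A^B$, and write $K=K_0+BK'$ with $0\le K_0<B$. Compute $\mu'=\mu A^{K_0}$ directly. Obtain $\nu$ from \eqref{eq:pad} applied to $\Gamma$, $\mu'$ and $\eta=N^{-20}$. Put $\mu^+=\nu(\Id-\Gamma)$. Then $\mu^+\ge\mu'$, the pair $(\mu^+,\nu)$ satisfies the hypothesis of Proposition~\ref{prop:coarsen}, and
\begin{equation}
\label{eq:padding}
\sum_{t\ge0}\nrm{(\mu^+-\mu')\Gamma^t}_1\le6H'N^{-19}\nrm\mu_1 .
\end{equation}
Let $\widehat\Gamma=\textsc{Coarsen}(A,\nu,H')$, and return $\textsc{Evolve}(\widehat\Gamma,\mu^+,K',H')$.

Fix $K_0$. The law of $(\nu,\widehat\Gamma)$ does not depend on $K'$, and $\mu^+(\Id-\widehat\Gamma)^{-1}=\nu$ on every outcome. We compare in turn
$$\widehat\mu_K,\qquad\mu^+\widehat\Gamma^{K'},\qquad\mu^+\Gamma^{K'},\qquad\mu'\Gamma^{K'}=\mu A^K,$$
using the induction hypothesis, Proposition~\ref{prop:coarsen} and \eqref{eq:padding}. Summed over $K'$, the expected $\ell_1$ error is $\bigO(\zeta H'\nrm\mu_1)$. By \eqref{eq:padding}, $\nu$ exceeds $\mu'(\Id-\Gamma)^{-1}$ by at most $6H'N^{-19}\nrm\mu_1$ in each entry. Hence the summed bias at $y$ is
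$$\bigO\bigl(\zeta\,(\mu'(\Id-\Gamma)^{-1})(y)+H'N^{-19}\nrm\mu_1\bigr).$$
Finally, sum over $K_0$ and use $\sum_{K_0<B}\mu A^{K_0}(\Id-\Gamma)^{-1}=\bar\mu$.
\end{proof}

\subsection{The law after \texorpdfstring{$k$}{k} steps}

\begin{theorem}[Law at a given time]
\label{thm:law}
There is a universal constant $c$ such that for every $\alpha>0$ a randomized algorithm achieves the following. Given a stochastic matrix $P$ on $n$ states, a distribution $\mu$, an integer $k\ge1$ and $\eps,\delta\in(0,1/2)$, it runs in time
$$\bigO\bigl(\nnz(P)\,(nk)^\alpha\,\eps^{-c}\log(1/\delta)\bigr)$$
and returns a distribution $\widehat\mu$ such that $\tv{\widehat\mu-\mu P^k}\le\eps$ with probability at least $1-\delta$.
\end{theorem}
\begin{proof}
Take $N$ to be the larger of $\lceil nk/\eps\rceil$ and a constant depending on $\alpha$, and let $\zeta=\eps/B^2$. We maintain a current distribution $\mu$ and a number $k'$ of remaining steps, initially $k$.

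While $k'\ge1$, let $H$ be the least power of $B$ exceeding $k'$, and draw $K$ uniformly among the integers in $[k'/2,k']$. Replace $\mu$ by $\textsc{Evolve}(e^{-1/H}P,\mu,K,H)$, normalized to have mass one, and replace $k'$ by $k'-K$.

The variable $K$ has at least $k'/2\ge H/(2B)$ possible values. By \eqref{eq:e-err}, the output multiplied by $e^{K/H}\le e$ is at expected $\ell_1$ distance $\bigO(B\zeta)$ from $\mu P^K$. Normalizing at most doubles this error. There are at most $1+\log_2k$ stages, and $P$ does not increase $\ell_1$ distances. The final expected error is thus $\bigO(B\zeta\log N)\le\eps/4$.

We stop a run that exceeds its time bound and let it return an arbitrary distribution. The expected error remains at most $\eps/2$. The error of an average is at most the average of the errors. By Hoeffding's inequality, it therefore suffices to average $\bigO(\eps^{-2}\log(1/\delta))$ independent runs.

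Each run takes time $\nnz(P)(B/\eps)^{c'}$ with $c'$ universal, and $B=\bigO((nk/\eps)^\alpha)$. Dividing $\alpha$ by a universal constant gives the stated bound.
\end{proof}

\begin{remark}[Continuous time]
Let $Q$ be a generator with jump rates at most $q$, and let $k=\lceil(1+qt)^2/\eps\rceil$. Comparing a Poisson variable with a Bernoulli variable shows that corresponding rows of $e^{tQ/k}$ and $\Id+tQ/k$ are within $(qt/k)^2$ in total variation. Theorem~\ref{thm:law} therefore computes $\mu e^{tQ}$ to error $2\eps$, with $1+qt$ in place of $k$ in the running time.
\end{remark}

\subsection{The mixing time from the worst initial state}
We cannot afford to apply Theorem~\ref{thm:law} to every initial state. We use instead the identity
\begin{equation}
\label{eq:columns}
\tv{e_yP^K-\varpi}=\sum_{x}\varpi(x)\Bigl(1-\frac{P^K(y,x)}{\varpi(x)}\Bigr)_+,
\end{equation}
which holds for any distribution $\varpi>0$. It shows that a few random columns of $P^K$ give information about all initial states at once.

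Proposition~\ref{prop:evolve} computes a column accurately only on average over $y$, and this could hide a slow initial state. However, the bias is small at \emph{every} $y$, and by convexity noise can only increase the expectation of $(1-\cdot)_+$. We thus obtain an upper bound at all states that is accurate at most of them. We then focus the accuracy on the states which have not yet been certified.

\begin{lemma}
\label{lem:test}
Let $P$ be ergodic, let $0<11\eps<\xi<1/2$ and $t\ge1$, and put $t'=\lfloor(1+2\eps)t\rfloor$. For every $\alpha>0$, there is a randomized test with running time $\bigO(\nnz(P)(nt)^\alpha\eps^{-c})$ which, with probability at least $2/3$, accepts if $d(t)\le\xi-11\eps$ and rejects if $d(t')\ge\xi$.
\end{lemma}
\begin{proof}
Take $N$ to be the larger of $\lceil2(n+1)t/\eps\rceil$ and a constant depending on $\alpha$, and let $\zeta=\eps^4/B^3$. Let $H$ be the least power of $B$ exceeding $2t$, and put $\rho=e^{-1/H}$. Let $W$ be the set of integers in $[t,(1+\eps)t]$. Then $H/|W|\le2B/\eps$.

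\medskip
\emph{A substitute for $\pi$.} Apply \eqref{eq:pad} to the matrix $(1-\eps^2/(3t))P$ and any distribution, and normalize the result. This gives a distribution $\varpi>0$ with $\tv{\varpi P-\varpi}\le\eps^2/(3t)$. Hence
\begin{equation}
\label{eq:varpi}
\tv{\varpi P^j-\varpi}\le\eps^2\qquad\text{for }j\le3t .
\end{equation}
Suppose that, for some $j\le3t$, all rows of $P^j$ are within $1/2-\eps$ of a common distribution. Then $\tv{\varpi-\pi}\le\eps^2+(1-2\eps)\tv{\varpi-\pi}$, and so
\begin{equation}
\label{eq:close}
\tv{\varpi-\pi}\le\eps .
\end{equation}
Define
$$g(y)=\frac1{|W|}\sum_{K\in W}\tv{e_yP^K-\varpi},\qquad\mathsf R=(1-\rho_1)\sum_{j\ge0}\rho_1^jP^j,\qquad\rho_1=e^{-1/(\eps^2t)} .$$
For $j\le\eps t$ and $K\in W$ we have $j+K\le t'$. By \eqref{eq:varpi}, contraction and convexity,
$$\tv{e_xP^{t'}-\varpi}\le(P^jg)(x)+\eps^2 .$$
The indices $j>\eps t$ have total weight at most $e^{-1/\eps}\le\eps$ in the stochastic matrix $\mathsf R$. Therefore
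\begin{equation}
\label{eq:cert}
\tv{e_xP^{t'}-\varpi}\le(\mathsf Rg)(x)+2\eps\qquad\text{for every }x .
\end{equation}

\emph{A one-sided estimate of $g$.} Let $\lambda$ be any distribution. Apply \eqref{eq:pad} to $\rho P$, the measure $(1-\rho)\lambda$ and $\eta=1/(3n)$. We obtain a measure $\omega$ such that
$$\rho\,\omega P\le\omega,\qquad\nrm\omega_1\le2,\qquad\min_y\omega(y)\ge N^{-4},\qquad\omega\ge(1-\rho)\lambda(\Id-\rho P)^{-1}.$$
Since $\rho_1\le\rho$, the last inequality implies
\begin{equation}
\label{eq:dominate}
\lambda\mathsf R\le\frac{1-\rho_1}{1-\rho}\,\omega\le\frac{4B}{\eps^2}\,\omega .
\end{equation}
The reversed kernel $(y,x)\mapsto\rho\,\omega(x)P(x,y)/\omega(y)$ is substochastic. Make it stochastic by adding an absorbing state, and multiply it by $\rho$. Call the result $A$. For a function $v\ge0$ and $\mu=\omega\circ v\trn$, we have
$$(\mu A^K)(y)=\rho^{2K}\omega(y)(P^Kv)(y)\qquad\text{for }y\in\calX .$$

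Draw $X\sim\varpi$ and, independently, $K$ uniform in $W$. Let $v=e_X\trn/\varpi(X)$, so that $\E v=\one$. For $y\in\calX$, put
$$\widehat v(y)=\frac{\rho^{-2K}\widehat\mu_K(y)}{\omega(y)},\qquad\widehat g(y)=(1-\widehat v(y))_+\in[0,1],$$
where $\widehat\mu_K=\textsc{Evolve}(A,\mu,K,H)$. By \eqref{eq:columns}, $g=\E(1-P^Kv)_+$.

Averaging over $X$ gives $\E\nrm\mu_1\le2$ and $\E\bar\mu(y)=\omega(y)/(1-\rho^2)\le2H\omega(y)$. Also $\rho^{-2K}\le e^2$. So \eqref{eq:e-err} and \eqref{eq:e-bias} yield
\begin{align*}
\E\sum_y\omega(y)\bigl|\widehat v(y)-(P^Kv)(y)\bigr|&=\bigO(B\zeta/\eps),\\
\E\,\bigl|\E[\widehat v(y)\mid X,K]-(P^Kv)(y)\bigr|&=\bigO(B\zeta/\eps)\qquad\text{for every }y .
\end{align*}
The map $a\mapsto(1-a)_+$ is convex and $1$-Lipschitz. By Jensen's inequality given $(X,K)$, the second bound implies $\E\widehat g\ge g-\eps$ at every state. Put $b=(\E\widehat g-g)_+$. The first bound and \eqref{eq:dominate} give $\lambda\mathsf Rb=\bigO(B^2\zeta/\eps^3)\le\eps/2$.

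Keeping $\omega$ fixed, let $\bar g$ be the average of $\lceil\eps^{-2}\log^2N\rceil$ independent copies of $\widehat g$. By Hoeffding's inequality, $|\bar g-\E\widehat g|\le\eps$ at every state w.o.p. Use (F1) to compute a function $\widetilde g$ that is within $\eps$ of $\mathsf R\bar g$ at every state. Then w.o.p.
\begin{equation}
\label{eq:sandwich}
\mathsf Rg-3\eps\le\widetilde g\le\mathsf Rg+\mathsf Rb+2\eps,\qquad\lambda\mathsf Rb\le\eps/2 .
\end{equation}

\emph{The test.} Start from $\calU=\calX$. In each round, compute $\widetilde g$ with $\lambda$ uniform on $\calU$, and remove from $\calU$ every $x$ with $\widetilde g(x)\le\xi-7\eps$. Accept if $\calU$ becomes empty within $\lceil\log_2n\rceil+1$ rounds, and reject otherwise. We may assume that \eqref{eq:sandwich} holds in every round.

Suppose that the test accepts. Then $\mathsf Rg\le\xi-4\eps$ at every state. By \eqref{eq:cert}, all rows of $P^{t'}$ are within $\xi-2\eps$ of $\varpi$. Thus \eqref{eq:close} holds, and $d(t')\le\xi-\eps<\xi$.

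Suppose that $d(t)\le\xi-11\eps$. Then \eqref{eq:close} holds again, so $g\le\xi-10\eps$ at every state. By Markov's inequality, $(\mathsf Rb)(x)\le\eps$ for at least half of the states $x\in\calU$. By \eqref{eq:sandwich}, all these states are removed. So $\calU$ is at least halved in each round, and the test accepts.

The test makes $\tO(\eps^{-2})$ calls to \textsc{Evolve} and to (F1). We stop it if it exceeds its time bound, and we rescale $\alpha$ as in Theorem~\ref{thm:law}.
\end{proof}

\begin{theorem}[Mixing time]
\label{thm:mix}
There is a universal constant $c$ such that for every $\alpha>0$ a randomized algorithm achieves the following. It is given an ergodic transition matrix $P$ on $n$ states, numbers $0<\eps<\xi<1/2$ and $\delta\in(0,1/2)$. Let $T=\tmix(\xi-\eps)$, which is not known to the algorithm. With probability at least $1-\delta$, it stops within time
$$\bigO\bigl(\nnz(P)\,(nT)^\alpha\,\eps^{-c}\log(1/\delta)\bigr)$$
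and returns an integer $\widehat t$ such that
$$\tmix(\xi)\le\widehat t\le(1+\eps)\,\tmix(\xi-\eps).$$
\end{theorem}
\begin{proof}
Let $\eps'=\eps/11$, $t_1=1$ and $t_{i+1}=\max\{t_i+1,\lfloor(1+\eps')t_i\rfloor\}$. For $i=1,2,\dots$, run the test of Lemma~\ref{lem:test} with parameters $t_i$, $\eps'$ and $\alpha/2$, and take the majority of $\bigO(\log(i/\delta))$ repetitions. With probability at least $1-\delta$, all the answers obey the lemma. At the first acceptance, return $\widehat t=\lfloor(1+2\eps')t_i\rfloor$.

Acceptance implies $d(\widehat t)<\xi$. The first $t_i$ that is at least $T$ satisfies $t_i\le(1+\eps')T$, and it is accepted if it is reached. Hence $\widehat t\le(1+2\eps')(1+\eps')T\le(1+\eps)T$. The number of values tested is $\bigO(\eps^{-1}\log(2T))$.
\end{proof}

\begin{corollary}
\label{cor:mix}
Let $\eps\in(0,1/4]$. With probability at least $1-\delta$, one can compute $\widehat t$ with $\tmix\le\widehat t\le(2+\eps)\tmix$ in time $\bigO(\nnz(P)(n\,\tmix)^\alpha\eps^{-c}\log(1/\delta))$.
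\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:mix} with $\xi=1/4$ and accuracy $\eps/2$. Since $d(2t)\le2d(t)^2$, we have $\tmix(1/8)\le2\tmix$.
\end{proof}

The dependence on $1/\eps$ in our bounds is polynomial. They therefore do not settle the question of \citet{sv} on computing entries of $P^k$ to high precision in nearly linear time. They are also of no use when $k$ or $\tmix$ is exponential in $n$, where repeated squaring is faster.

\begin{oproblem}
Can the factors $(nk)^\alpha$ and $(nT)^\alpha$ in Theorems~\ref{thm:law} and~\ref{thm:mix} be replaced by powers of $\log(nk)$ and $\log(nT)$?
\end{oproblem}

\section{Algorithm}
\label{sec:alg}

\subsection{Pseudo-code}
Both theorems call \textsc{Evolve}, whose main steps are collected below. The procedure \textsc{Sketch} is that of Proposition~\ref{prop:sketch}$(b_L)$. Its argument is stored as a multiple of the implicit power $A^B$ plus an explicit matrix.

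\begin{center}
\fbox{\begin{minipage}{0.88\textwidth}
\begin{tabbing}
\quad\=\quad\=\kill
\textbf{function} \textsc{Evolve}$(A,\mu,K,H)$\\
\>\textbf{if} $H=1$ \textbf{return} $\mu$\\
\>$\mu'\gets\mu A^{K\bmod B}$\\
\>$\nu\gets$ solution of \eqref{eq:pad} for $A^B$, $\mu'$ and $\eta=N^{-20}$\\
\>$\widehat\Gamma\gets\textsc{Coarsen}(A,\nu,H/B)$\\
\>\textbf{return} $\textsc{Evolve}(\widehat\Gamma,\ \nu-\nu A^B,\ \lfloor K/B\rfloor,\ H/B)$\\[1ex]
\textbf{function} \textsc{Coarsen}$(A,\nu,H)$\\
\>$s\gets\lceil1/\zeta\rceil$, \ $Z\gets0$\\
\>\textbf{for} $i=1,\dots,s$\\
\>\>$\Phi\gets\textsc{Sketch}\bigl((1-\tfrac{i-1}s)A^B+Z,\ \nu,\ H\bigr)$\\
\>\>$Z\gets Z+\textsc{Sample}(A,\nu,\Phi)/s$\\
\>\textbf{return} $Z$
\end{tabbing}
\end{minipage}}
\end{center}

\subsection{Note on the computational complexity}
\label{sec:complexity}
We must check that the exponent $c$ does not grow with the depth of the recursion, which depends on $\alpha$. Section~\ref{sec:proof-sample} shows that \textsc{Sample} is fast, and that its output has at most $m_0=n(B/\zeta)^{c_0}$ non-zero entries \emph{whatever the size of its input}. Here $c_0$ is universal.

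The recursion in Proposition~\ref{prop:sketch} has $\bigO(1)$ levels in $L$, and $\bigO(1)$ levels in $k$ for each value of $L$. Each call makes $\bigO(1)$ further calls. The whole recursion tree therefore has $\bigO(1)$ nodes. Every explicit transition matrix in it is either an input matrix or a convex combination of $\bigO(1)$ outputs of \textsc{Sample} and possibly the input $S$. Apart from the calls to \textsc{Sample}, each node costs $\tO(B)$ products of such a matrix with a vector, and $\tO(Bn)$ further operations.

The procedure \textsc{Coarsen} computes $s\le2/\zeta$ sketches and samples, and its output has at most $sm_0$ non-zero entries. The procedure \textsc{Evolve} makes $\bigO(1)$ calls to \textsc{Coarsen} and to (F1). Hence all these procedures are fast. We have not tried to optimize $c$, and the implied constants grow rapidly as $\alpha$ decreases.

\section{Proofs}
\label{sec:proofs}

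\subsection{Auxiliary lemmas}

\subsubsection{Proof of Lemma~\ref{lem:energy}}
\label{sec:proof-energy}
Write $\phi^I=uF_I$. Sorting the terms of $F_I$ by their last step gives
$$\phi^I_{t+1}=\phi^I_tM_0+\sum_{i\in I}\phi_t^{I\setminus\{i\}}D_i,$$
with $\phi^\emptyset_0=u$ and $\phi^I_0=0$ for $I\ne\emptyset$. We also use this formula to define $\phi^I_H$. Put
$$p_t^I=\En_{M_0}(\phi_t^I),\qquad a_t=3\kappa\sum_{i\in I}\bigl(p_t^{I\setminus\{i\}}\bigr)^{1/2}.$$
Each $D_i$ is a difference of two elements of $\calK$, and the energies of $\Gamma$ are at most $3/2$ times those of $M_0$. Hence $|u'D_ih|\le3\kappa\sqrt{\En_{M_0}(u')\Es_{M_0}(h)}$ for all $u',h$. Lemma~\ref{lem:step} now gives
\begin{equation}
\label{eq:dissipate}
\nrm{\phi^I_{t+1}}^2\le\nrm{\phi^I_t}^2-p^I_t+2a_t\sqrt{p^I_t}+a_t^2\le\nrm{\phi^I_t}^2-\tfrac12p^I_t+3a_t^2 .
\end{equation}

For $(i)$, let $U_I=(\sum_{t<H}p_t^I)^{1/2}$. When $I=\emptyset$, both $U_I$ and $\nrm{\phi^I_t}$ are at most $\nrm u$. When $I\ne\emptyset$, summing \eqref{eq:dissipate} shows that both are at most $(6\sum_ta_t^2)^{1/2}$. By Minkowski's inequality, this is at most $8\kappa\sum_{i\in I}U_{I\setminus\{i\}}$. Induction on $|I|$ proves $(i)$.

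For $(ii)$, let $V_I=(\sum_{t<H}(t+1)p_t^I)^{1/2}$. Multiply \eqref{eq:dissipate} by $t+1$ and sum by parts. This gives $V_I^2\le2\tn{\phi^I}^2+6\sum_t(t+1)a_t^2$, and therefore
$$V_I\le\sqrt2\,\tn{\phi^I}+8\kappa\sum_{i\in I}V_{I\setminus\{i\}} .$$
The same inequality holds for every subset of $I$. Since $8\kappa r\le1/4$, it follows that $\max_{J\subseteq I}V_J\le2\max_{J\subseteq I}\tn{\phi^J}$. We conclude with $\En_\Gamma\le\frac32\En_{M_0}$. \qed

\subsubsection{Proof of Lemma~\ref{lem:entropy}}
\label{sec:proof-entropy}
Let $\rho=e^{-1/H}$, $\mu_t=\mu M^t$ and $f_t=\mu_t/\nu$. Then $\nrm\nu_1=\nrm\mu_1/(1-\rho)\le2H\nrm\mu_1$, and $\sum_{t\ge0}f_t(a)=1$ for every state $a$. By the Cauchy--Schwarz inequality,
$$\sum_{t<H}|f_t(a)-f_t(a')|\le2\Bigl(\sum_{t<H}\bigl(\sqrt{f_t(a)}-\sqrt{f_t(a')}\bigr)^2\Bigr)^{1/2}.$$
So \eqref{eq:past} holds when $\Psi$ has the rows $2\psi_t$ for $t<H$, where $\psi_t=\nu\circ\sqrt{f_t}$.

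Fix $t$ and $y$. Let $Z_y$ be a random variable that takes the value $f_t(a)$ with probability $\nu(a)M(a,y)/\nu(y)$, and the value $0$ with the remaining probability. Then $\E Z_y=f_{t+1}(y)$ and $\E\sqrt{Z_y}=(\psi_tM)(y)/\nu(y)$. Hence
$$\En_M(\psi_t)=\nrm{\mu_t}_1-\nrm{\mu_{t+1}}_1+\sum_y\nu(y)\operatorname{Var}\sqrt{Z_y}.$$
The inequality $(\sqrt x-1)^2\le x\log x-x+1$ gives
$$\operatorname{Var}\sqrt{Z_y}\le\E\bigl(\sqrt{Z_y}-\sqrt{\E Z_y}\bigr)^2\le\E[Z_y\log Z_y]-\E Z_y\log\E Z_y .$$
Let $h_t=\sum_a\mu_t(a)\log(1/f_t(a))$, which is non-negative. Since the rows of $M$ sum to $\rho$, the last display yields
$$\sum_y\nu(y)\operatorname{Var}\sqrt{Z_y}\le h_{t+1}-\rho h_t .$$
By Jensen's inequality, for $t\le H$,
$$h_t\le\nrm{\mu_t}_1\log\frac{\nrm\nu_1}{\nrm{\mu_t}_1}\le\nrm\mu_1\log(2eH).$$
Summing over $t$ and using $(1-\rho)H\le1$, we obtain
$$\sum_{t<H}\En_M(\psi_t)\le\nrm\mu_1+h_H+(1-\rho)\sum_{t<H}h_t\le\nrm\mu_1\bigl(1+2\log(2eH)\bigr).$$
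This proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:sample}}
\label{sec:proof-sample}

\subsubsection{Factorization of the skipped chain}
Let $\rho$ be the row sum of $\Gamma$. Encode the states as binary strings of length $\lceil\log_2n\rceil$, and generate each transition one bit at a time. The intermediate indices are the pairs (current state, prefix of the next state) that have positive probability. This gives a factorization
$$\Gamma=\rho R_1R_2\cdots R_p,\qquad p=\tO(B),$$
where each $R_j$ is a rectangular stochastic matrix with at most two non-zero entries per row. Its number of columns $n_j$ is at most $\nnz(A)$, and $n_p=n$. Put $R_{>j}=R_{j+1}\cdots R_p$. Let $\mathcal Q$ be the set of differences of two rows of the same matrix $R_{>j}$.

We maintain an explicit matrix $X\ge0$, initially $\rho\,\Id$. For $j=1,\dots,p$, we replace $X$ by $XR_j$, which at most doubles its number of entries. We then perform thinning rounds, described next, until $\nnz(X)\le\Lambda(n+n_j)$. The final $X$ is the output $S$. At stage $j$, we track the $n\times n$ matrix $Y=XR_{>j}$. It starts at $\Gamma$, ends at $S$, and changes only during thinning rounds.

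\subsubsection{A thinning round}
Let $\tau\in(0,1)$ be a parameter, to be chosen below. View $X$ as a bipartite graph on $n+n_j\le N^3$ vertices, in which the edge $e=(a,y)$ has weight $w_e=\nu(a)X(a,y)$. For a row $u$ and a column $h$, define
$$\nabla_eu=\frac{u(a)}{\nu(a)}-\frac{(uX)(y)}{(\nu X)(y)},\qquad\nabla_eh=(R_{>j}h)(y)-(Yh)(a).$$
Each is the difference across $e$ of a function on the vertices. We extend $\nabla_e$ to $\Psi$ row by row, and to $\Phi$ column by column. The matrices $R_{>j}\Phi$ are precomputed, so all the vectors $\nabla_e\Phi$ are available. We protect two sets of edges.
\begin{enumerate}
\item Give each edge the length $1/w_e$, and let $\varsigma=\bigO(\log N)$ bound the stretch in (F3). Extract $\lceil\varsigma/\tau\rceil$ spanners, each from the graph left by the previous ones, and protect their edges.
\item Protect the $\lceil n/\tau\rceil$ edges for which $w_e|\nabla_e\Phi|^2$ is largest.
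\end{enumerate}
Apply (F2), with its integer parameter equal to $\lceil3/\alpha\rceil$, to the unprotected edges. We obtain edge-disjoint cycles of length at most $\ell=\tO(1)$. Choose $\Lambda=\tO(1/\tau)$, with $\Lambda\ge1/\tau$, so that at most $\Lambda(n+n_j)/2$ edges are protected or left over.

For a cycle $C=(a_1,y_1,a_2,y_2,\dots)$ with cyclic indices, let $w_C=\min_{e\in C}w_e$, and put
$$\Delta_C=w_C\sum_i(\chi_{a_i}-\chi_{a_{i+1}})\,e_{y_i}=w_C\sum_i(\chi_{a_i}-\chi_{a_{i+1}})(e_{y_i}-e_{y_1}).$$
We replace $X$ by $X+\sum_C\sigma_C\Delta_C$, where the $\sigma_C$ are independent uniform signs. This changes the weights along each cycle by $\pm w_C$ alternately. So $X$ stays non-negative, no edge is created, and each cycle loses an edge with probability at least $1/2$.

Since $\nu\Delta_C=0$, $\Delta_C\one=0$ and $R_{>j}\one=\one$, we always have $\nu Y=\nu\Gamma$ and $Y\one=\Gamma\one$. In particular, $Y$ is admissible. It is also a bounded martingale, and the procedure stops almost surely. This proves $(i)$.

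Each round has at least $\nnz(X)/(2\ell)$ cycles, which is at least $B$ for our choice of $\tau$. By Hoeffding's inequality, w.o.p.\ a third of them lose an edge. Since $\nnz(X)\le N^3$, the total number of rounds is w.o.p.\ at most some $p_0=\bigO(p\ell\log N)=\tO(B)$ that does not depend on $\tau$. We define $\tau$ by
$$\beta=\sqrt{\ell^3\tau}\,\log N,\qquad2p_0\beta=\kappa .$$
Then $1/\tau=\tO(B^2/\kappa^2)$, and the output has at most $2\Lambda n$ entries. Each round acts on $\bigO(\Lambda\,\nnz(A))$ edges, at a cost of $\tO(1/\tau+B)$ per edge. Thus the output is sparse and the procedure is fast.

\subsubsection{Bounds on the gradients}
We claim that
\begin{equation}
\label{eq:grad}
\sum_ew_e(\nabla_eu)^2\le\En_Y(u),\qquad\sum_ew_e(\nabla_eh)^2\le\Es_Y(h).
\end{equation}
The first sum equals $\rho\nrm u^2-\sum_y(uX)(y)^2/(\nu X)(y)$. By the Cauchy--Schwarz inequality and $\nu Y\le\nu$, the subtracted quantity is at least $\nrm{uY}^2$. The second sum equals
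$$\sum_y(\nu X)(y)\,(R_{>j}h)(y)^2-(2-\rho)\nrm{Yh}^2 .$$
By Jensen's inequality and $\nu Y\le\nu$, its first term is at most $\nrm h^2$. This proves \eqref{eq:grad}, which extends to $\Psi$ and $\Phi$ by summation.

Let $e$ be an unprotected edge. Its endpoints are joined by $\lceil\varsigma/\tau\rceil$ edge-disjoint paths, each with $\sum_{e'}1/w_{e'}\le\varsigma/w_e$. Apply the Cauchy--Schwarz inequality along each path, average over the paths, and use \eqref{eq:grad}. This gives the first two of the bounds
\begin{equation}
\label{eq:single}
w_e(\nabla_eu)^2\le\tau\En_Y(u),\qquad w_e(\nabla_eh)^2\le\tau\Es_Y(h),\qquad w_e|\nabla_e\Phi|^2\le\tau\Es_Y(\Phi)/n .
\end{equation}
The third follows from \eqref{eq:grad} and the second protection rule.

\subsubsection{Concentration in one round}
A round adds $Z=\sum_C\sigma_CZ_C$ to $Y$, where $Z_C=\Delta_CR_{>j}$. Telescoping along the cycle gives
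$$\sum_i|u(\chi_{a_i}-\chi_{a_{i+1}})|\le\sum_{e\in C}|\nabla_eu|,\qquad|(e_{y_i}-e_{y_1})R_{>j}h|\le\sum_{e\in C}|\nabla_eh| .$$
Since $w_C\le w_e$ on $C$, the Cauchy--Schwarz inequality yields
\begin{equation}
\label{eq:cycle}
(uZ_Ch)^2\le\ell^2\Bigl(\sum_{e\in C}w_e(\nabla_eu)^2\Bigr)\Bigl(\sum_{e\in C}w_e(\nabla_eh)^2\Bigr).
\end{equation}
Bound one of the two factors by \eqref{eq:single}, and sum the other over the edge-disjoint cycles using \eqref{eq:grad}. We obtain
$$\sum_C\sup_{h\ne0}\frac{(uZ_Ch)^2}{\Es_Y(h)}\le\ell^3\tau\,\En_Y(u),\qquad\sum_C\sup_{u\ne0}\frac{(uZ_Ch)^2}{\En_Y(u)}\le\ell^3\tau\,\Es_Y(h).$$
In coordinates where $\En_Y$ and $\Es_Y$ are Euclidean, these are the two hypotheses of (F4). Hence, w.o.p.,
\begin{equation}
\label{eq:round1}
|uZh|\le\beta\sqrt{\En_Y(u)\Es_Y(h)}\qquad\text{for all }u,h .
\end{equation}

Now let $\phi$, $F$ and $\Psi$ be as in $(iii)$. The trajectory $\phi Z_CF$ is $w_C$ times the sum over $i$ of the scalar series $\phi(\chi_{a_i}-\chi_{a_{i+1}})$ multiplied by $q_iF$, where $q_i=(e_{y_i}-e_{y_1})R_{>j}\in\mathcal Q$. By \eqref{eq:young}, \eqref{eq:past} and \eqref{eq:future},
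$$\tn{\phi Z_CF}\le w_C\sum_i|\Psi(\chi_{a_i}-\chi_{a_{i+1}})|\,|q_i\Phi| .$$
The argument that gave \eqref{eq:cycle} applies verbatim to the vector-valued gradients. Using the third bound in \eqref{eq:single}, and then \eqref{eq:grad} for $\Psi$, we get
$$\sum_C\tn{\phi Z_CF}^2\le\ell^3\tau\,\En_Y(\Psi)\,\Es_Y(\Phi)/n .$$
Regard each trajectory as a matrix with a single row, in orthonormal coordinates. Then (F4) shows that, w.o.p.,
\begin{equation}
\label{eq:round2}
\tn{\phi ZF}\le\beta\sqrt{\En_Y(\Psi)\,\Es_Y(\Phi)/n}.
\end{equation}

\subsubsection{Summation over the rounds}
W.o.p.\ there are at most $p_0$ rounds, and \eqref{eq:round1} holds in each of them. By Lemma~\ref{lem:step}, each round multiplies both energies of $Y$ by at most $1+3\beta$. Since $e^{3p_0\beta}=e^{3\kappa/2}\le2$, we have $\En_Y\le2\En_\Gamma$ and $\Es_Y\le2\Es_\Gamma$ throughout. The increments $Z$ add up to $S-\Gamma$, and $2p_0\beta=\kappa$. Summing \eqref{eq:round1} over the rounds therefore proves $(ii)$, and summing \eqref{eq:round2} proves $(iii)$. \qed

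\end{document}
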